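# A class number formula for ring class characters of quartic CM fields

Claude

*Autonomous unpublished manuscript*

**Introduction.**

We split the analytic class number formula for a ring class field of a quartic CM field into one formula for each character. The L-functions in question vanish to order two at $s=0$. The formula we obtain is the one predicted by the Bloch–Kato conjecture [2], or by Chinburg's strong Stark conjecture [8], and we prove it at all primes outside an explicit finite set.

Let $E$ be a quartic CM field with real quadratic subfield $F$. By a *ring class character* we mean a finite order Hecke character of $E$ which is trivial on $\mathbb A_F^\times$. If $F$ has class number one, every character of the class group of $E$ is of this kind. Let $H/E$ be a finite abelian extension, with group $G$, all of whose characters are ring class characters. Call a prime $p$ *admissible* if it is unramified in $H/\mathbb Q$ and

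$$p\nmid 30\,[H:E]\prod_{\mathfrak v}(N\mathfrak v^2-1), \tag{0.1}$$

where $\mathfrak v$ runs over the primes of $F$ which ramify in $E$.

Fix such a $p$, and let $\mathfrak o\subset\bar{\mathbb Q}\subset\mathbb C$ be the valuation ring of a place above it. For a character $\chi\ne1$ of $G$, let $\mathcal U_\chi$ and $\mathrm{Cl}_\chi$ be the $\chi$-eigenspaces of $\mathcal O_H^\times\otimes\mathfrak o$ and $\mathrm{Cl}(H)\otimes\mathfrak o$. The first is free, with a basis $u_1,u_2$. The second has the form $\bigoplus_j\mathfrak o/p^{e_j}$. Choose embeddings $\iota_1,\iota_2$ of $E^{\rm ab}$ in $\mathbb C$ above the two real places of $F$, write $\log_i(u\otimes a)=a\log|\iota_iu|$, and put

$$\mathrm{Reg}(\chi)=\det(\log_iu_j),\qquad h_\chi=p^{\sum e_j}. \tag{0.2}$$

**Theorem 1.** *Let $p$ be admissible. For every character $\chi\neq1$ of $G$, the number $L''(0,\chi)/\mathrm{Reg}(\chi)$ is algebraic, and*

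$$\frac{L''(0,\chi)}{\mathrm{Reg}(\chi)}\ \in\ h_\chi\cdot\mathfrak o^\times .$$

The theorem is deduced in section 6 from two results. Suppose that $\chi^2\ne1$ and that $H$ is the field cut out by $\chi$. An *auxiliary field* is a finite ring class extension $H'\supset H$ of $E$ such that $P=\mathrm{Gal}(H'/H)$ is a $p$-group, and such that $H'/H$ ramifies only above primes $\mathfrak L$ of $E$ which are split over $F$, unramified in $H$, and satisfy

$$N\mathfrak L\equiv1\bmod p,\qquad\chi(\mathfrak L)\ne1. \tag{0.3}$$

Then $\mathrm{Gal}(H'/E)=G\times P$. Let $\mathcal U'_\chi$ be the $\chi$-eigenspace for $G$ in $\mathcal O_{H'}^\times\otimes\mathfrak o$. A tensor $\mathbf w\in\mathcal U'_\chi\otimes_{\mathfrak o}\mathcal U'_\chi$ is *balanced* if $(g\otimes1)\mathbf w=(1\otimes g)\mathbf w$ for all $g\in P$. Its *norm* is $(N_{H'/H}\otimes1)\mathbf w\in\mathcal U_\chi\otimes\mathcal U_\chi$.

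**Theorem 2.** *The number $\alpha=L''(0,\chi)/\mathrm{Reg}(\chi)$ is algebraic. For every auxiliary field, $\alpha(u_1\otimes u_2-u_2\otimes u_1)$ is the norm of a balanced tensor.*

**Theorem 3.** *Let $\alpha\in\bar{\mathbb Q}$. If $\alpha(u_1\otimes u_2-u_2\otimes u_1)$ is the norm of a balanced tensor for every auxiliary field, then $\alpha\in h_\chi\mathfrak o$.*

Theorem 2 occupies sections 1–4. From CM values of functions on products of Shimura curves we construct an integral class in $H^1(X,\omega)\otimes(\text{units})$, where $X$ is a Hilbert modular surface for $F$. The two logarithms of this class are theta series of weight one. The balanced tensor is the Serre pairing of two such classes. Theorem 3 is proved in section 5, by choosing the auxiliary field so that its class group has support of codimension two.

The analogue of Theorem 1 is due to Mazur and Wiles [18] over $\mathbb Q$ and to Rubin [22] over imaginary quadratic fields. The strong Stark conjecture is also known for rational valued characters [24], and at odd primes for totally odd characters [20]. For higher orders of vanishing, Rubin [23] and Burns, Sakamoto and Sano [5] obtain such formulas *assuming* integral forms of Stark's conjecture. We know of no earlier unconditional result for $E$ beyond those which reduce to smaller base fields or to rational characters.

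Several of the ideas used below are due to others. Duke and Li [9], Ehlen [10] and Viazovska [26] found logarithms of algebraic numbers in mock modular forms and regularized inner products of weight one. Bruinier [3] constructed Borcherds lifts over totally real fields. Li [17] multiplied a Hilbert theta series of weight one by a holomorphic form in order to integrate it, and related the resulting coefficients to CM values; Proposition 2.1 is an integral version of this idea. Horawa [12] conjectured that units govern the rational structure of $H^1(X,\omega)$, and noted the link with Stark's conjecture. Section 5 borrows the patching device of Taylor and Wiles [25], the use of Bockstein maps and Massey products as in [16], and the comparison of Euler systems with determinants as in [4].

**Notation.** We write $x\doteq y$ if $x/y\in\mathfrak o^\times$. Let $\eta$ be the character of $E/F$, let $\rho$ be the complex conjugation defined by $\iota_1$, and let $\mathcal G=\mathrm{Gal}(E^{\rm ab}/E)$, viewed as a quotient of $\mathbb A_{E,f}^\times$. For $\tau\in\mathbb H^2$, put $v_i=\mathrm{Im}\,\tau_i$ and $q^\nu=e(\nu_1\tau_1+\nu_2\tau_2)$. A series in $q$ is *modular* if it is the expansion of a holomorphic modular form for some congruence subgroup. Finally, $\beta_1(t)=\int_1^\infty e^{-tu}u^{-1}du$.

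## §1. Theta classes on Hilbert modular surfaces.

Let $\mathfrak d$ be the different of $F$ and let $\mathfrak n$ be an ideal divisible by $8$. Let $\Gamma$ be the principal congruence subgroup of level $\mathfrak n$ in $SL_2(F)\cap\begin{pmatrix}\mathcal O_F&\mathfrak d^{-1}\\ \mathfrak d&\mathcal O_F\end{pmatrix}$. Let $X$ be a smooth toroidal compactification of $\Gamma\backslash\mathbb H^2$, with boundary $D$ and line bundle $\omega$ of forms of parallel weight one. We use the following facts.

(a) The space $M_k(\Gamma)$ has a basis with integral Fourier coefficients. The spaces $H^1(X,\omega)$ have $\bar{\mathbb Q}$-structures compatible with change of level and with the action of $SL_2(F)$.

(b) If $p\nmid D_FN\mathfrak n$, then $X$ has a smooth proper model $\mathcal X$ over $\mathfrak o$ with $\omega^2\simeq\Omega^2(\log D)$. The boundary is a union of polygons of projective lines, on which $\omega$ is trivial. The sections of $\omega^k$ on $\mathcal X$ are the forms with Fourier coefficients in $\mathfrak o$. For (a) and (b), see [21] and [7].

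(c) The cohomology of $\omega^k$, resp. $\omega^k(-D)$, is computed by the Dolbeault complex of forms of moderate growth, resp. rapid decay [11]. By the Kawamata–Viehweg theorem, $H^1(X,\omega^k(-D))=0$ for $k\ge3$.

Let $H^1_!$ be the image of $H^1(X,\omega(-D))$ in $H^1(X,\omega)$. It carries the Serre pairing, which is defined over $\bar{\mathbb Q}$ and is given on rapidly decreasing forms by

$$\langle\xi,\xi'\rangle=\int_{\Gamma\backslash\mathbb H^2}\xi\wedge\xi'\wedge d\tau_1\wedge d\tau_2 . \tag{1.1}$$

In the situation of (b), call a class *integral* if it comes from $H^1(\mathcal X,\omega)$.

**Lemma 1.1.** *If $\xi,\xi'\in H^1_!$ are integral, then $\langle\xi,\xi'\rangle\in\mathfrak o$.*

*Proof.* The module $H^1(D,\omega)$ is free over $\mathfrak o$, so an integral representative of $\xi$ restricts to zero on $D$ and lifts to $H^1(\mathcal X,\omega(-D))$. Its product with $\xi'$ lies in $H^2(\mathcal X,\Omega^2)$ and has trace in $\mathfrak o$. Analytically, the trace is $\pm(2\pi i)^{-2}\int$, and the isomorphism in (b) is multiplication by a unit times $(2\pi i)^2d\tau_1\wedge d\tau_2$. $\square$

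Let $U=F^8$ with the sum of squares as quadratic form. For $a\in\frac12\mathcal O_F/\mathcal O_F$, let $\phi_a$ be the characteristic function of $(a+\hat{\mathcal O}_F)^8$. Its theta series is

$$\theta_a=\Big(\sum_{x\in a+\mathcal O_F}q^{x^2}\Big)^8\in M_4(\Gamma). \tag{1.2}$$

These four forms have no common zero on $X$, nor on $\mathcal X$. Indeed, the inner sums are the second order theta constants of the universal principally polarized abelian surface [19]. In the interior they are the coordinates of the image of the origin under the base point free system $|2\Theta|$. At a cusp, their vector of constant terms is obtained from $(1,0,0,0)$ by a matrix invertible over $\mathbb Z[\frac12,\zeta_8]$.

Let $\mathbb W=\mathbb A_{E,f}$ with quadratic form $Q=\mathbf b\,N_{E/F}$, where $\mathbf b\in\mathbb A_{F,f}^\times$ and $\eta(\mathbf b)=-1$. For $i=1,2$ there is a hermitian line $W_i$ over $E$, negative at the place $i$ and positive at the other, with $W_i\otimes\mathbb A_f\simeq\mathbb W$. We fix such identifications; the one for $W_2$ will be specified in section 2. For a Schwartz function $\phi\in S(\mathbb W)$, put

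$$\vartheta_i(\phi)=\sum_{w\in W_i}\phi(w)\,q^{Q(w)}e^{-v_iR(w)}\ \bar\partial\log v_i,\qquad R(w)=4\pi|Q(w)_i|. \tag{1.3}$$

The sum is antiholomorphic in $\tau_i$ and holomorphic in the other variable. Thus $\vartheta_i(\phi)$ is a closed $(0,1)$-form of weight one, for any $\Gamma$ which fixes $\phi$ in the Weil representation. The same formula, with $R(u+w)=R(w)$, defines a form $\vartheta_i(\Phi)$ of weight $5$ for $\Phi\in S(\mathbb V)$, where $\mathbb V=U(\mathbb A_f)\oplus\mathbb W$.

For an idèle $s$, let $\Phi^s(u+w)=\Phi(u+\bar ss^{-1}w)$. For a character $\psi$ of $\mathcal G$, put

$$\vartheta_i(\Phi)_\psi=\int_{\mathcal G}\psi(s)^{-1}\vartheta_i(\Phi^s)\,ds,\qquad \mathrm{vol}(\mathcal G)=1, \tag{1.4}$$

and similarly for $\phi$. This vanishes unless $\psi$ is a ring class character. If $\psi\ne1$, it has no constant term at any cusp, and so decreases rapidly.

Call $\psi$ *regular* if $\psi\neq\psi^\rho$, that is, if $\psi$ does not factor through the norm to $F$. A ring class character is regular when $\psi^2\ne1$. Let $\mathcal M=(E^{\rm ab})^\times\otimes\bar{\mathbb Q}$, and let $u\mapsto u_\psi$ be the projection to the eigenspace $\mathcal M_\psi$.

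**Lemma 1.2.** *If $\psi$ is regular, then $\log_1:\mathcal M_\psi\to\mathbb C$ is injective.*

*Proof.* By Baker's theorem [1], $\log_1u=0$ implies $\rho u=-u$. But $\rho u\in\mathcal M_{\psi^\rho}$. $\square$

Say that $\phi$ or $\Phi$ is *punctured* at a finite place $\mathfrak v$ if it vanishes whenever $w_{\mathfrak v}=0$. A *primitive* of a $(0,1)$-form $\xi$ is a smooth function $f$ of the same weight with $\bar\partial f=\xi$. Suppose that $f$ is a primitive of $\sum_jh_j\vartheta_i(\phi_j)$, with $h_j$ modular and $\phi_j$ punctured. Then

$$f^+=f+\sum_jh_j\sum_{w\in W_i}\phi_j(w)\,\beta_1(v_iR(w))\,q^{Q(w)} \tag{1.5}$$

is holomorphic and invariant under a subgroup of finite index in $\Gamma_\infty$. By Koecher's principle it is a series in the $q^\nu$ with $\nu\gg0$ or $\nu=0$. Its coefficient of $q^\nu$ is the limit, as $t\to\infty$, of the coefficient of $q^\nu$ in $f$ at $v=(t,t)$. Clearly $(hf)^+=hf^+$ for modular $h$.

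**Lemma 1.3.** *Let $\xi=\vartheta_i(\phi)_\psi$, with $\phi$ punctured and $\psi$ regular. Let $f_a$ be primitives of $\theta_a\xi$ of moderate growth, which exist by (c).*

*(i) The class $[\xi]\in H^1(X,\omega)$ is represented, on the covering by the sets $\{\theta_a\ne0\}$, by the Čech cocycle $(\theta_bf_a^+-\theta_af_b^+)/\theta_a\theta_b$.*

*(ii) Let $\lambda:\mathbb C\to\bar{\mathbb Q}$ be $\bar{\mathbb Q}$-linear, and apply it to series and to cohomology classes by means of (a). Suppose that for each point of $\mathbb H^2$ there are a modular form $h$ with algebraic coefficients, not vanishing there, and a primitive $f_h$ of $h\xi$ such that $\lambda(f_h^+)$ is modular. Then $\lambda[\xi]=0$.*

*Proof.* The $f_a/\theta_a$ are local primitives of $\xi$, and $\theta_bf_a-\theta_af_b=\theta_bf_a^+-\theta_af_b^+$. This gives (i).

In (ii), the series $hf_a^+-\theta_af_h^+$ is modular, and hence so is $h\,\lambda(f_a^+)$. The quotient of this form by $h$ is independent of $h$, so it is holomorphic. Thus $\lambda(f_a^+)$ is modular, and $\lambda[\xi]$ becomes a coboundary at some deeper level. Pullback to a deeper level is injective. $\square$

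## §2. CM values and units.

Let $\delta\in F$ be totally positive. We can write $U=U_1\oplus U_2$ with $U_1\simeq(E,\delta N_{E/F})$. Then $U_1\oplus W_1=(B,\delta\,\mathrm{Nrd})$ for a quaternion algebra $B=E\oplus Ej$ which is split at the first real place only.

Let $M_K$, for $K\subset B_f^\times$, be the associated Shimura curves over $F$. We recall the following from [27], §3.1. There is a CM point $\mathbf z$ of the tower, defined over $E^{\rm ab}$, on which $s\in\mathcal G$ acts by right translation by the idèle $s$. (This normalizes the reciprocity map. The choice is immaterial, since $L(s,\chi)=L(s,\chi^{-1})$.) Under $\iota_i$, the curve $M_K$ is uniformized by the algebra $B_i\supset E$ which is split at the real place $i$ only and has $B_{i,f}=B_f$. Moreover $\mathbf z=[z_0,1]$, where $z_0$ is fixed by $E^\times$. The complement of $E$ in $B_2$ is a model for $W_2$, and we use the resulting identification with $\mathbb W$.

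Let $\Phi\in S(\mathbb V)$ be $\mathbb Z$-valued, punctured, and fixed by $\Gamma$. Take $K$ sufficiently small, fixing $\Phi$ on both sides, and such that

$$F_+^\times\cap\mathrm{Nrd}\,K=(F^\times\cap K)^2 . \tag{2.1}$$

By Chevalley's theorem on units, (2.1) can be achieved without changing $K$ at a given prime. Let $\mathcal S\subset M_K\times M_K$ be the union of the squares of the geometric components; it is defined over $F$. For $\nu\gg0$, let $Z_\nu$ be the divisor on $\mathcal S$ given by the Hecke correspondence

$$y\longmapsto\sum_{u\in U_2}\ \ \sum_{\substack{x\in B_f^\times/K^1\\ Q(x)=\nu-Q(u)\gg0}}\Phi(x+u)\ yx , \tag{2.2}$$

where $K^1$ is the subgroup of reduced norm one. Put $Z_0=0$ and $V_i=U\oplus W_i$. A point $z\in\mathbb H^2$ determines a negative plane in $B_i$ at the place $i$. For $x\in V_i$, let $R(x,z)$ be $-4\pi$ times the norm of the projection of $x$ to this plane. By (2.1), the pullback of $Z_\nu$ under $z\mapsto([z_1,g],[z_2,g])$ is

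$$\sum_{x\in V_i,\ Q(x)=\nu}\Phi(g^{-1}xg)\,\{R(x,z)=0\}, \tag{2.3}$$

where $g$ acts trivially on $U_2$. Since $\Phi$ is punctured, no $Z_\nu$ contains a point $(\mathbf zs,\mathbf zs)$.

**Proposition 2.1.** *There is a series $\mathbf u(\Phi)=\sum u_\nu q^\nu$, with $u_\nu\in(E^{\rm ab})^\times\otimes\mathbb Q$, such that for every regular $\psi$ and $i=1,2$,*

$$\log_i\mathbf u(\Phi)_\psi=f^+$$

*for some primitive $f$ of $\vartheta_i(\Phi)_\psi$ of moderate growth on $\Gamma\backslash\mathbb H^2$. If $\vartheta_1(\Phi)_\psi=0$, then $\mathbf u(\Phi)_\psi=0$. If the component of $\Phi$ at $p$ is the characteristic function of a self-dual lattice, then we may take $u_\nu\in(E^{\rm ab})^\times\otimes\mathbb Z_{(p)}$.*

By a *relation* we mean a finite $\mathbb Z_{(p)}$-linear combination $c=\sum c(\nu)\mathsf a_\nu$ of Fourier coefficients which vanishes on $M_5(\Gamma)$. For a smooth function $f$, let $c_t(f)$ be the same combination of the coefficients of the $q^\nu$ at $v=(t,t)$. For $\xi=\xi_1\bar\partial v_1+\xi_2\bar\partial v_2$, put $c_t(\xi)=c_t(\xi_1+\xi_2)$. Then $c_t(\bar\partial f)=\frac d{dt}c_t(f)$. The following lemma is proved in section 3.

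**Lemma 2.2.** *For every relation $c$ there is a linear functional $\mu$ on smooth $(0,1)$-forms of weight $5$, continuous for uniform convergence on a compact set, such that $\mu(\bar\partial f)=c_1(f)$ for all smooth $f$ of weight $5$.*

*Proof of Proposition 2.1.* Let $c$ be a relation and put $Z=\sum c(\nu)Z_\nu$.

We first show that $Z$ is principal. The space $V_1$ is anisotropic, of signatures $(8,2)$ and $(10,0)$. Choose a neat compact open subgroup $K'\subset\mathrm{Spin}(V_1)(\mathbb A_f)$ which fixes $\Phi$, and arrange that it contains $K^1\times K^1$. By (2.3), on each component of $\mathcal S(\mathbb C)$ the divisor $Z$ is the pullback of a combination $Z'$ of special divisors on a projective quotient $Y=\Gamma'\backslash\mathcal D$. Here $\mathcal D$ is the domain of $V_1$, and $\Gamma'$ is cut out by a conjugate of $K'$.

The cohomology classes of the special divisors are the coefficients of a modular form for $\Gamma$ [15]. Hence $Z'$ has class zero in $H^2(Y,\mathbb Q)$. After clearing denominators prime to $p$, its line bundle is therefore given by a character of $\Gamma'$. By Kneser's theorem [13], the congruence kernel of a spin group in at least $8$ variables and of real rank at least $2$ has order at most $2$. So $\Gamma'^{\rm ab}$ is finite, with the same odd part as $K'^{\rm ab}$.

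Under the last hypothesis of the proposition, we take $K'$ hyperspecial at almost all places, including those above $p$, and pro-$\ell$ at each remaining place above a prime $\ell$. The hyperspecial factors are perfect, so $K'^{\rm ab}$ has order prime to $p$.

By Hilbert's Theorem 90 we conclude that $Z=\mathrm{div}\,\Psi$ with $\Psi\in F(\mathcal S)^\times\otimes\mathbb Q$. Under the last hypothesis, $\Psi\in F(\mathcal S)^\times\otimes\mathbb Z_{(p)}$. Put $u(c)=\Psi(\mathbf z,\mathbf z)^{-2}$.

Next we compute its logarithms. Fix $i$ and $s$, and let

$$\vartheta(z)=\sum_{x\in V_i}\Phi^s(x)\,q^{Q(x)}e^{-v_iR(x,z)}\ \bar\partial\log v_i .$$

This is a form of weight $5$ in $\tau$, equal to $\vartheta_i(\Phi^s)$ at $z=(z_0,z_0)$. Put $\mathcal I(\xi)=\mu(\xi)+\int_1^\infty c_t(\xi)\,dt$, so that

$$\mathcal I(\bar\partial f)=\lim_{t\to\infty}c_t(f). \tag{2.4}$$

Then

$$\mathcal I(\vartheta(z))=\mu(\vartheta(z))+\sum_{x\in V_i}c(Q(x))\,\Phi^s(x)\,\beta_1(R(x,z)).$$

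Since $\beta_1(t)+\log t$ is smooth at $0$, the function $\mathcal I(\vartheta(z))+2\log|\iota_i\Psi|$ is smooth on the component of $\mathcal S(\mathbb C)$ containing $(\mathbf zs,\mathbf zs)$.

The form $\partial_z\bar\partial_z\beta_1(v_iR(x,z))$ extends smoothly, as a constant multiple of the Kudla–Millson form; see [14], §11. Its theta series $\Theta$ has weight $5$ in $\tau$, and $\bar\partial_\tau\Theta=\pm\partial_z\bar\partial_z\vartheta(z)$. Away from the $Z_\nu$ with $c(\nu)\neq0$ we have $c_t(\Theta)\to0$. By (2.4) our smooth function is pluriharmonic, hence constant. Thus

$$\log_i(s\,u(c))=\mathcal I(\vartheta_i(\Phi^s))+C(s),$$

where $C(s)$ depends only on the component, and so only on $N_{E/F}(s)$. Integrating against a regular character removes $C$. By (2.4),

$$\log_iu(c)_\psi=c(f^+) \tag{2.5}$$

for every primitive $f$ of $\vartheta_i(\Phi)_\psi$.

Finally, choose indices $\nu_j$ such that the $\mathsf a_{\nu_j}$ form a basis of the $\mathbb Z_{(p)}$-module spanned by all the functionals $\mathsf a_\nu$ on $M_5(\Gamma)$. For each $\nu$ there is a unique relation $c_\nu=\mathsf a_\nu-\sum_jn_{\nu j}\mathsf a_{\nu_j}$. Put $u_\nu=u(c_\nu)$. By (c) there is a primitive $f$ of moderate growth, and we subtract a modular form so that all $\mathsf a_{\nu_j}(f^+)$ vanish. Then (2.5) reads $\log_i(u_\nu)_\psi=\mathsf a_\nu(f^+)$. If $\vartheta_1(\Phi)_\psi=0$, then $f=0$, and Lemma 1.2 gives $\mathbf u(\Phi)_\psi=0$. $\square$

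The next result, also proved in section 3, controls the valuations.

**Proposition 2.3.** *Let $\mathfrak P$ be a finite place of $E^{\rm ab}$ above a prime $\mathfrak p$ of $F$. There are a choice of $\delta$ and a nonzero characteristic function $\Phi_{\mathfrak p}$, punctured if $\mathfrak p$ does not split in $E$, with the following property. Let $\Phi^{\mathfrak p}$ be $\mathbb Z$-valued, and punctured if $\mathfrak p$ splits. Then $\mathbf u(\Phi_{\mathfrak p}\otimes\Phi^{\mathfrak p})$ can be chosen so that $\mathrm{ord}_{\mathfrak P}\,\mathbf u(\Phi_{\mathfrak p}\otimes\Phi^{\mathfrak p})_\psi$ is modular for all regular $\psi$.*

We can now construct the classes. Let $\mathcal M_{\mathfrak o}$ be the image of $(E^{\rm ab})^\times\otimes\mathfrak o$ in $\mathcal M$. For a character $\chi$ of order prime to $p$, write $\psi\equiv\chi$ if $\psi\chi^{-1}$ has $p$-power order.

**Theorem 2.4.** *Let $\phi\in S(\mathbb W)$ be $\mathbb Z$-valued, factorizable, fixed by $\Gamma$, and punctured at an inert prime.*

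*(i) For every regular $\psi$ there is a unique $\kappa_\psi\in H^1_{!,\bar{\mathbb Q}}\otimes\mathcal M_\psi$ with $\log_i\kappa_\psi=[\vartheta_i(\phi)_\psi]$ for $i=1,2$.*

*(ii) We have $\mathrm{ord}_{\mathfrak P}\,\kappa_\psi=0$ for every finite place $\mathfrak P$.*

*(iii) Suppose that $p\nmid D_FN\mathfrak n$ and that $\phi_p$ is the characteristic function of a self-dual lattice. If $\chi$ is regular and of order prime to $p$, then $\sum_{\psi\equiv\chi}\kappa_\psi$ comes from $H^1(\mathcal X,\omega)\otimes\mathcal M_{\mathfrak o}$.*

*Proof.* (i) Put $\mathbf u_a=\mathbf u(\phi_a\otimes\phi)$, formed with $\delta=1$, and $\mathbf k_{ab}=\theta_b\mathbf u_a-\theta_a\mathbf u_b$. By Proposition 2.1, $\log_1(\mathbf k_{ab})_\psi\in M_9(\Gamma)$. By Lemma 1.2 and (a), $(\mathbf k_{ab})_\psi$ lies in $M_9(\Gamma,\bar{\mathbb Q})\otimes\mathcal M_\psi$. Let $\kappa_\psi$ be the class of the cocycle $(\mathbf k_{ab})_\psi/\theta_a\theta_b$. Its logarithms are given by Lemma 1.3(i). Lemma 1.2 shows that it is unique and lies in $H^1_!\otimes\mathcal M_\psi$.

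(iii) All $\psi\equiv\chi$ are regular, and only finitely many contribute. The sum of the corresponding projections is an idempotent for the prime-to-$p$ part of $\mathcal G$, so it preserves $\mathcal M_{\mathfrak o}$. Hence $\sum_{\psi\equiv\chi}(\mathbf k_{ab})_\psi$ has coefficients in $\mathcal M_{\mathfrak o}$. By (b), it defines a cocycle for the covering of $\mathcal X$ by the sets $\{\theta_a\ne0\}$.

(ii) We may assume that $\psi$ is a ring class character. We may also assume that it is trivial on $E_{\mathfrak p}^\times$, since otherwise $\mathrm{ord}_{\mathfrak P}$ vanishes on $\mathcal M_\psi$. By Lemma 1.2 there is a $\bar{\mathbb Q}$-linear $\lambda:\mathbb C\to\bar{\mathbb Q}$ with $\lambda\circ\log_1=\mathrm{ord}_{\mathfrak P}$ on $\mathcal M_\psi$. We must show that $\lambda[\vartheta_1(\phi)_\psi]=0$. This statement does not involve $\delta$.

Take $\delta$ and $\Phi_{\mathfrak p}$ from Proposition 2.3. Write $\Phi_{\mathfrak p}=\sum_{j=1}^m1_{A_j}\otimes\varphi_j$, with disjoint nonempty compact open sets $A_j\subset U_{\mathfrak p}$ and nonzero $\varphi_j\ge0$. Put $\xi_j=\vartheta_1(\varphi_j\otimes\phi^{\mathfrak p})_\psi$. For a characteristic function $\varphi$ on $U(\mathbb A_f^{\mathfrak p})$, Propositions 2.1 and 2.3 give a primitive $f$ of

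$$\sum_j\theta(1_{A_j}\otimes\varphi)\,\xi_j$$

with $\lambda(f^+)$ modular.

Fix $\tau\in\mathbb H^2$ and rational vectors $x_l\in A_l$. As the support of $\varphi=\varphi^{(l)}$ shrinks to $x_l$, the value $\theta(1_{A_j}\otimes\varphi^{(l)})(\tau)$ tends to $q^{Q(x_l)}$ if $j=l$ and to $0$ otherwise. So we can arrange that $h=\det\big(\theta(1_{A_j}\otimes\varphi^{(l)})\big)$ does not vanish at $\tau$. By Cramer's rule, each $h\xi_j$ has a primitive $f_h$ with $\lambda(f_h^+)$ modular. Lemma 1.3(ii) gives $\lambda[\xi_j]=0$.

Now consider the kernel of $\phi'\mapsto\lambda[\vartheta_1(\phi')_\psi]$ on $\bar{\mathbb Q}$-valued Schwartz functions. It is stable under $SL_2(F)$, hence under $SL_2(\mathbb A_{F,f})$. At $\mathfrak p$ the map factors through the coinvariants of $S(\mathbb W_{\mathfrak p})$ under the norm one group $E^1_{\mathfrak p}$. These coinvariants are irreducible under $SL_2(F_{\mathfrak p})$: they form a constituent of the unitary principal series induced from $\eta_{\mathfrak p}$. The function $\varphi_1$ has nonzero image in them, because $\int\varphi_1\ne0$. Hence the kernel contains $S(\mathbb W_{\mathfrak p})\otimes\phi^{\mathfrak p}$, and in particular $\phi$. $\square$

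## §3. Two deferred proofs.

*Proof of Lemma 2.2.* Let $X_T$ be the compact set obtained by removing from $\Gamma\backslash\mathbb H^2$ the region $v_1v_2>T$ at each cusp, and fix a large $T_0$. Through a point $\tau$ of a cusp region passes the holomorphic disc

$$\zeta\longmapsto\big(\mathrm{Re}\,\tau_1+iv_1e^{\zeta-\zeta^2/4},\ \mathrm{Re}\,\tau_2+iv_2e^{-\zeta-\zeta^2/4}\big).$$

On this disc, $\log(v_1v_2)$ changes by $-\frac12|\zeta|^2+O(|\zeta|^3)$. Applying the Cauchy–Pompeiu formula a bounded number of times, on such discs of a fixed small radius, gives

$$\sup_{X_T}|f|\le C_T\Big(\sup_{X_{T_0}}|f|+\sup_{X_T}|\bar\partial f|\Big). \tag{3.1}$$

By the Hahn–Banach theorem it suffices to show that $|c_1(f)|\le T\sup_{X_T}|\bar\partial f|$ for some $T$. If not, there are $f_n$ with $c_1(f_n)=1$ and $\bar\partial f_n\to0$ locally uniformly. Subtract modular forms so that $m_n=\sup_{X_{T_0}}|f_n|$ is minimal.

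If $m_n$ is bounded, then by (3.1) and the Cauchy–Pompeiu formula a subsequence converges locally uniformly to a holomorphic function of weight $5$. This is a modular form by Koecher's principle, and $c$ takes the value $1$ on it, which is impossible. If $m_n$ is unbounded, a subsequence of $f_n/m_n$ converges to a modular form at distance $1$ from $M_5(\Gamma)$, which is also impossible. $\square$

*Proof of Proposition 2.3.* Choose $\delta$ so that $B_{\mathfrak p}=M_2(F_{\mathfrak p})$, with $\mathcal O_{E,\mathfrak p}\subset M_2(\mathcal O_{\mathfrak p})$. Take $K_{\mathfrak p}=GL_2(\mathcal O_{\mathfrak p})$. Let $\Phi_{\mathfrak p}$ be the characteristic function of the product of $\Xi=K_{\mathfrak p}\,\mathrm{diag}(\varpi^2,1)K_{\mathfrak p}$ with a lattice in $U_{2,\mathfrak p}$.

Suppose that $\mathfrak p$ does not split. Then the $\mathcal O_{E,\mathfrak p}$-stable lattices form one vertex, or two adjacent vertices, of the tree. So $x\mathcal O_{\mathfrak p}^2$ is not $\mathcal O_{E,\mathfrak p}$-stable for $x\in\Xi$. In particular $\Phi_{\mathfrak p}$ is punctured.

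By Carayol [6], $M_K$ has a smooth proper model at $\mathfrak p$, and the Hecke correspondences extend to finite correspondences on it. Each geometric component of $\mathcal S$ has irreducible reduction. Therefore

$$\mathrm{ord}_{\mathfrak P}(s\,u(c))=-2\sum_\nu c(\nu)\,m_\nu(s)+C(s). \tag{3.2}$$

Here $C(s)$ depends only on $N_{E/F}(s)$, and $m_\nu(s)$ is obtained from the sum (2.2) by replacing $yx$ with the local intersection number $(\mathbf zsx\cdot\mathbf zs)_{\mathfrak P}$. The series $\sum_\nu c_\nu(m)q^\nu$ differs from $m=\sum m_\nu(s)q^\nu$ by an element of $M_5(\Gamma)$. It therefore suffices to show that $m$ is modular. We use the description of the reduction of CM points in [6], §11, and [27], §§8.2, 8.4.

If $\mathfrak p$ splits, then $\mathbf zsx$ and $\mathbf zs$ can have the same reduction only if $(sx)^{\mathfrak p}\in E^\times s^{\mathfrak p}K^{\mathfrak p}$. This is excluded at the punctured place, so $m=0$.

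If $\mathfrak p$ does not split, let $B'$ be the totally definite algebra obtained from $B$ by changing the invariants at $\mathfrak p$ and at the first real place. The completion of the model along the supersingular locus is $B'^\times\backslash\big(\mathcal N\times B_f^{\mathfrak p,\times}/K^{\mathfrak p}\big)$, where $\mathcal N$ is Lubin–Tate space. The point $\mathbf zg$ is $[n(g_{\mathfrak p}),g^{\mathfrak p}]$, and the endomorphism ring of $n(g_{\mathfrak p})$ is the order of $E_{\mathfrak p}$ preserving $g_{\mathfrak p}\mathcal O_{\mathfrak p}^2$. For $\gamma\in B_{\mathfrak p}'^\times$, put

$$I(\gamma)=\sum_{x\in\Xi/K_{\mathfrak p}}\big(n(s_{\mathfrak p}x)\cdot\gamma\,n(s_{\mathfrak p})\big).$$

The two points in each term have different endomorphism rings, so they never coincide. Hence $I$ is locally constant. It vanishes unless $\mathrm{ord}_{\mathfrak p}\mathrm{Nrd}\,\gamma=2$, since otherwise the points lie on different components of $\mathcal N$. So $I$ is a Schwartz function on $B'_{\mathfrak p}$. Using (2.1), we obtain

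$$m=\sum_{\gamma\in B',\ u\in U_2}I(\gamma)\,1_{\rm lattice}(u_{\mathfrak p})\,\Phi^{\mathfrak p}(s^{-1}\gamma s+u)\ q^{\delta\,\mathrm{Nrd}\,\gamma+Q(u)} .$$

This is a theta series of a positive definite form in ten variables, and so is modular of weight $5$. $\square$

## §4. The cup product.

In this section we prove Theorem 2. Let $H'$ be an auxiliary field. Since $p\ge7$ is unramified in $E$, there is a prime $\mathfrak q\nmid p$ of $F$, inert in $E$ and unramified in $H'$, with $N\mathfrak q\not\equiv\pm1\bmod p$. Let $\Sigma$ consist of $\mathfrak q$ and the primes of $F$ which ramify in $H'$. We claim that

$$L^\Sigma(1,\chi)\doteq L(1,\chi). \tag{4.1}$$

Where $\chi$ ramifies, the omitted factor is $1$. At $\mathfrak q$ it is $1-N\mathfrak q^{-2}$. At the remaining primes ramified in $E/F$ it is $1\pm N\mathfrak v^{-1}$, a unit by (0.1). At the primes ramified in $H'/H$ it is a unit by (0.3).

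Let $\mathbf b$ be a uniformizer at $\mathfrak q$ and $1$ elsewhere. Let $\phi_{\mathfrak v}$ be the characteristic function of $1+\mathfrak v^n\mathcal O_{E,\mathfrak v}$ for $\mathfrak v\in\Sigma$, with $n$ large, and of $\mathcal O_{E,\mathfrak v}$ otherwise. We use $\phi$ both on $\mathbb W$ and on the space $\mathbb W'$ defined by $-\mathbf b$. We can take a level $\mathfrak n$ whose prime factors are exactly the primes in $\Sigma$ and those above $2$.

Let $J$ be the stabilizer of $\phi$ in $\mathbb A^1_{E,f}$. Through $s\mapsto\bar s/s$, the group $\tilde G=\mathbb A^1_{E,f}/E^1J$ is the Galois group of a ring class field $\tilde H$. For large $n$ we have $\tilde H\supset H'$ and $E^1\cap J=1$. Write $\vartheta_1(\phi)_\chi=g\,\bar\partial\log v_1$, and let $\|g\|^2$ be the integral of $|g|^2v_1v_2$ over $\Gamma\backslash\mathbb H^2$ for the hyperbolic measure.

**Lemma 4.1.** $\ |\tilde G|\cdot\|g\|^2\doteq L''(0,\chi)$.

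*Proof.* Define $\tilde\chi$ on $\mathbb A^1_{E,f}$ by $\tilde\chi(\bar s/s)=\chi(s)^{-1}$. Unfolding (1.4), we find that the $\nu$th Fourier coefficient of $g$, for $\nu_1<0<\nu_2$, has squared modulus $|\tilde G|^{-2}A(\nu)$. Here $A=\prod A_{\mathfrak v}$ is supported on the values of $Q$, and

$$A_{\mathfrak v}(Q(w))=\Big|\int_{E^1_{\mathfrak v}}\tilde\chi(h)\phi_{\mathfrak v}(hw)\,dh\Big|^2,\qquad \mathrm{vol}(J_{\mathfrak v})=1 .$$

Let $Z_{\mathfrak v}(s)=\int A_{\mathfrak v}(x)|x|^sd^\times x$, where the units have volume one. For $\mathfrak v\notin\Sigma$, summing the geometric series gives

$$Z_{\mathfrak v}(s)=\zeta_{\mathfrak v}(s)L_{\mathfrak v}(s,\eta)L_{\mathfrak v}(s,\chi)/\zeta_{\mathfrak v}(2s).$$

For $\mathfrak v\in\Sigma$, $A_{\mathfrak v}$ is the characteristic function of $\mathbf b_{\mathfrak v}N(1+\mathfrak v^n\mathcal O_{E,\mathfrak v})$. So $Z_{\mathfrak v}(1)/\zeta_{\mathfrak v}(1)$ is a power of the residue characteristic.

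By the Rankin–Selberg method, $\|g\|^2/\mathrm{vol}(\Gamma\backslash\mathbb H^2)$ is $(4\pi)^{-2}$ times the mean density of the squared coefficients in the quadrant. To find this density, detect $F^\times$ and the signs by Hecke characters of $F$. Since $\chi$ is regular, only the twists of $\prod Z_{\mathfrak v}(s)$ by $1$ and $\eta$ have a pole at $s=1$. They contribute equally, because $\eta$ is constant on the support of $A$. Comparing with the characteristic function of $\hat{\mathcal O}_F$, which has density $D_F^{-1/2}$, we get

$$\frac{\|g\|^2}{\mathrm{vol}(\Gamma\backslash\mathbb H^2)}=\frac{2}{(4\pi)^2\sqrt{D_F}\,|\tilde G|^2}\lim_{s\to1}\frac{\prod Z_{\mathfrak v}(s)}{\zeta_F(s)}\doteq\frac{L^\Sigma(1,\eta)L^\Sigma(1,\chi)}{\pi^2|\tilde G|^2\,\zeta_F^\Sigma(2)} . \tag{4.2}$$

At level one the volume is $2D_F^{3/2}\zeta_F(2)/\pi^2$. The index of $\Gamma$ is $N\mathfrak n^3\prod_{\mathfrak v|\mathfrak n}(1-N\mathfrak v^{-2})$, and the factors above $2$ are units since $p\geq7$. Thus $\mathrm{vol}(\Gamma\backslash\mathbb H^2)\doteq\pi^{-2}\zeta_F^\Sigma(2)$. The class number formulas for $E$ and $F$ give

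$$|\tilde G|\doteq\frac{h_E}{h_F}\prod_{\mathfrak v\in\Sigma}\big(N\mathfrak v-\eta(\mathfrak v)\big)\doteq\pi^{-2}L^\Sigma(1,\eta).$$

Hence $|\tilde G|\,\|g\|^2\doteq\pi^{-2}L^\Sigma(1,\chi)$. Now use (4.1) and the functional equation

$$\tfrac12L''(0,\chi)=\pm(2\pi)^{-2}\sqrt{D_E\,N\mathfrak f(\chi)}\ L(1,\chi).\qquad\square$$

*Proof of Theorem 2.* Let $\kappa_\psi$ and $\kappa'_\psi$ be the classes of Theorem 2.4 for $\mathbb W$ and $\mathbb W'$. Put

$$\mathbf w=(1\otimes\rho)\Big\langle\sum_{\psi\equiv\chi}\kappa_\psi,\ \sum_{\psi'\equiv\chi^{-1}}\kappa'_{\psi'}\Big\rangle\in\mathcal M\otimes\mathcal M . \tag{4.3}$$

Only characters of $\tilde G$ contribute. By Theorem 2.4(iii) and Lemma 1.1, $\mathbf w\in\mathcal M_{\mathfrak o}\otimes\mathcal M_{\mathfrak o}$. By Theorem 2.4(ii), both of its factors lie in $\mathcal O_{\tilde H}^\times\otimes\bar{\mathbb Q}$.

The spherical Hecke operators at a split prime $\mathfrak L\bar{\mathfrak L}\nmid\mathfrak n$ are defined over $\bar{\mathbb Q}$ and are self-adjoint for (1.1). They act on $\vartheta_1(\phi)_\psi$, and hence on $\kappa_\psi$, through the Satake parameter $\psi(\mathfrak L)^{\pm1}$. The same holds for $\kappa'_\psi$. So $\langle\kappa_\psi,\kappa'_{\psi'}\rangle=0$ unless $\psi'=\psi^{\pm1}$, and in (4.3) only $\psi'=\psi^{-1}$ is possible. Therefore

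$$\mathbf w=\sum_{\psi\equiv\chi}\mathbf w_\psi,\qquad\mathbf w_\psi\in\mathcal M_\psi\otimes\mathcal M_\psi . \tag{4.4}$$

Let $\mathbf w'=(N_{\tilde H/H'}\otimes1)\mathbf w$. By (4.4) it is balanced, and both of its factors lie in $\mathcal U'_\chi\otimes\mathbb Q$. We check that they lie in $\mathcal U'_\chi$. The part of $(E^{\rm ab})^\times\otimes\mathfrak o$ on which the prime-to-$p$ part of $\mathcal G$ acts by $\chi$ is torsion free, since $\chi$ is unramified at $p$ and the action on $\mu_p$ is not. So an element of it with a nonzero multiple in $\mathcal U'_\chi$ is fixed by $\mathrm{Gal}(E^{\rm ab}/H')$ and has all valuations zero. It therefore lies in $\mathcal U'_\chi$. Thus $\mathcal U'_\chi$ is saturated in $\mathcal M_{\mathfrak o}$, and $\mathbf w'\in\mathcal U'_\chi\otimes\mathcal U'_\chi$. Its norm is $[\tilde H:H]\,\mathbf w_\chi$.

It remains to compute $\mathbf w_\chi$. Since $\bar\partial\log v_1\wedge\bar\partial\log v_1=0$, we have $(\log_1\otimes\log_1)\mathbf w_\chi=0$. By Lemma 1.2, the ratio $\log_1u_1/\log_1u_2$ is transcendental. Hence the symmetric part of $\mathbf w_\chi$ vanishes, and

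$$[\tilde H:H]\,\mathbf w_\chi=\alpha'(u_1\otimes u_2-u_2\otimes u_1),\qquad\alpha'\in\mathfrak o .$$

The space $W'_2$ is $W_1$ with the opposite form. So $\log_2\kappa'_{\chi^{-1}}$ is a value of $\chi$ times the class of $\bar g\,\bar\partial\log v_2$. Likewise $\log_2\circ\rho$ is a value of $\chi$ times $\log_2$ on $\mathcal M_{\chi^{-1}}$, because the two complex conjugations differ by an element of $\mathcal G$. Applying $\log_1\otimes\log_2$ and Lemma 4.1, we find

$$\alpha'\,\mathrm{Reg}(\chi)\doteq|\tilde G|\cdot\|g\|^2\doteq L''(0,\chi). \tag{4.5}$$

Thus $\alpha\doteq\alpha'$, and a unit multiple of $\mathbf w'$ has the required norm. $\square$

## §5. Class groups of auxiliary fields.

We now prove Theorem 3. Let $\mathcal O\subset\mathfrak o$ be the strict henselization of $\mathbb Z_{(p)}$, with residue field $\mathbb F$. It contains the values of $\chi$, and we form eigenspaces over $\mathcal O$ until the last step. Let $r=\dim(\mathrm{Cl}_\chi\otimes\mathbb F)$. We may assume that $r\ge1$. For an auxiliary field $H'$, put $\Lambda=\mathcal O[P]$, and write $a\mapsto a(0)$ for the augmentation.

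**Lemma 5.1.** *There is an exact sequence*

$$0\to\mathcal U'_\chi\to\Lambda^{r+2}\xrightarrow{\ A\ }\Lambda^r\to\mathrm{Cl}(H')_\chi\to0$$

*with $A(0)\equiv0\bmod p$. On $P$-invariants, $A$ induces the matrix $A(0)$, which has kernel $\mathcal U_\chi$ and cokernel $\mathrm{Cl}_\chi$.*

*Proof.* Choose a finite set $S_0$ of primes of $E$, split completely in $H'$, such that the primes above them generate the class groups of $H$ and $H'$. The $S_0$-units of $H'$ form the kernel of the surjection from the $S_0$-idèles to the idèle class group.

The group $G$ acts trivially on the Tate cohomology of $P$ in the idèle class group. The cohomology of the $S_0$-idèles comes from the primes $\mathfrak L$ ramified in $H'/H$. By local class field theory, it is induced from modules on which the decomposition groups in $G$ act trivially. By (0.3), the $\chi$-parts of all these groups vanish.

So the $\chi$-part of the $S_0$-units is cohomologically trivial. It is torsion free, hence free over $\Lambda$, of rank $|S_0|+2$. Map it to the $\chi$-part of the divisors supported above $S_0$, which is free of rank $|S_0|$. On $P$-invariants this is the corresponding map for $H$. Splitting off the invertible part gives $A$. $\square$

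Each $\xi\in\mathrm{Hom}(P,\mathbb F)$ defines a homomorphism $\Lambda\to\mathbb F[\varepsilon]/(\varepsilon^2)$ by $g\mapsto1+\varepsilon\xi(g)$. It carries $A$ to $\varepsilon A_\xi$ for a matrix $A_\xi$ over $\mathbb F$.

**Proposition 5.2.** *For every $n\ge1$ there is an auxiliary field with $P\simeq(\mathbb Z/p^n)^2$ such that $A_\xi$ has rank $r$ for all $\xi\ne0$.*

*Proof.* Let $\mathsf C\subset H^1(E,\mathbb F(\chi))$ be the space of unramified classes. It has dimension $r$. Let

$$\mathsf U\subset H^1(E,\mathbb F(\chi^{-1})(1))=(H^\times\otimes\mathbb F)_\chi$$

be the subspace on which all valuations vanish modulo $p$. It is an extension of $\mathrm{Cl}_\chi[p]$ by $\mathcal U_\chi/p$, so it has dimension $r+2$. For $c\in\mathsf C$ and $u\in\mathsf U$, the Brauer class $c\cup u$ is everywhere locally trivial, and hence zero. So there is a cochain $b$, with values in $\mathbb F(1)$, such that

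$$b(gh)=b(g)+g\,b(h)+c(g)\cdot g\,u(h). \tag{5.1}$$

We choose $b$ bilinearly in $(c,u)$.

These cochains factor through the maximal pro-$p$ extension of $H(\mu_p)$. Its Galois group over $F$ is a semidirect product $\mathcal P\rtimes\Delta$, where $\Delta=\mathrm{Gal}(H(\mu_p)/F)$ has order prime to $p$. We may suppose that $\Delta$ contains a complex conjugation $\rho$. We normalize $c$, $u$ and $b$ to vanish on $\Delta_E=G\times\mathrm{Gal}(E(\mu_p)/E)$. On $\mathcal P$, the maps $c$ and $u$ are homomorphisms, and

$$b([g,h])=c(g)u(h)-c(h)u(g). \tag{5.2}$$

Let $\mathcal E$ be a finite elementary abelian $\Delta$-quotient of $\mathcal P$ through which all $c$ and $u$ factor. We may assume that $\mathcal E^G=0$. Then every element of $\mathcal E$ lifts to an element of $\mathcal P$ which fixes $\mu_{p^\infty}$.

The classes $c$ factor through the summand of $\mathcal E$ on which $\mathrm{Gal}(E(\mu_p)/E)$ acts trivially. The classes $u$ factor through the summand on which it acts as on $\mu_p$. After tensoring with $\mathbb F$, the element $\rho$ interchanges the $\chi$ and $\chi^{-1}$ eigenspaces in each summand. These eigenspaces are distinct, so the $\rho$-invariant vectors project onto either one. We can therefore choose $g_1,\dots,g_r$ and $h_1,\dots,h_{r+2}$ in $\mathcal P$ with the following properties:

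(i) they fix $\mu_{p^\infty}$, and their images in $\mathcal E$ are $\rho$-invariant;

(ii) the $g_i$ give a basis of the dual of $\mathsf C$, and annihilate $\mathsf U$;

(iii) the $h_i$ give a basis of the dual of $\mathsf U$, and annihilate $\mathsf C$.

Choose $\sigma_0\in G$ with $\chi(\sigma_0)\ne1$, and put

$$\sigma_1=\sigma_0\prod_{i=1}^r[g_i,h_i],\qquad\sigma_2=\sigma_0\prod_{i=1}^r[g_i,h_{i+1}] .$$

Then $c$ and $u$ vanish on $\sigma_j$ and on $\rho\sigma_j\rho^{-1}$. By (5.1), (5.2) and (i),

$$b(\sigma_j)=b(\rho\sigma_j\rho^{-1})=\sum_ic(g_i)\,u(h_{i+j-1}). \tag{5.3}$$

Let $L\supset H(\mu_p)$ be a finite Galois extension of $F$ through which all the cochains factor. Let $S$ be a finite $\rho$-stable set of primes of $E$ which generates $\mathrm{Cl}(E)$ and contains those ramified in $L/F$. Both $\sigma_j$ act trivially on

$$L_n=E\big(\mu_{p^n},(\mathcal O_{E,S}^\times)^{1/p^n}\big).$$

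Indeed, $L_n/E(\mu_{p^n})$ is abelian, and $\sigma_0$ fixes $E(\mu_p)$ and has order prime to $p$.

By Chebotarev's theorem, choose primes $\mathfrak L_1,\mathfrak L_2\notin S$ of $E$, above distinct split primes of $F$, with Frobenius elements $\sigma_1,\sigma_2$ in $LL_n$. Since $\mathfrak L_j$ splits in $L_n$, class field theory gives a character $y_j:\mathcal G\to\mathbb Z/p^n$ which is totally ramified at $\mathfrak L_j$, unramified elsewhere, and trivial on the decomposition groups at $S$. Let $H'$ be the compositum of $H$ with the fields cut out by the two ring class characters $s\mapsto y_j(s/\bar s)$. It is an auxiliary field with $P\simeq(\mathbb Z/p^n)^2$.

Suppose that $\xi\neq0$ and $cA_\xi=0$, where $c$ is a linear form on $\mathbb F^r=\mathrm{Cl}_\chi\otimes\mathbb F$, that is, an element of $\mathsf C$. We must show that $c=0$.

The assumption says that $c$ lifts to a $\Lambda$-linear map $\mathrm{Cl}(H')_\chi\to\mathbb F[\varepsilon]$. As $\chi\neq1$, inflation–restriction turns this into a cocycle $c+\varepsilon c'$ for the character $\chi(1+\varepsilon\xi)$, unramified over $H'$. Thus $dc'=-\xi\cup c$. Since $db=-c\cup u$, the cochain

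$$c'\cup u+\xi\cup b$$

is a $2$-cocycle with values in $\mathbb F(1)$. Its local invariants sum to zero.

At a prime in $S$, the character $\xi$ is trivial and $c'$ is an unramified cocycle. It pairs trivially with $u$, so the invariant vanishes. At any other prime, apart from the $\mathfrak L_j$ and $\bar{\mathfrak L}_j$, all the cochains are unramified, and the invariant again vanishes.

On the decomposition group at $\mathfrak L_j$, the cochains $c$ and $u$ vanish, and $b$ is an unramified homomorphism. The invariant there is $t_j(b(\sigma_j))$, where $t_j:\mathbb F(1)\to\mathbb F$ is given by the restriction of $\xi$ to tame inertia. At $\bar{\mathfrak L}_j$ the invariant is $t_j(b(\rho\sigma_j\rho^{-1}))$, with the same $t_j$, because $\rho$ acts by $-1$ both on $\xi$ and on $\mathbb F(1)$. Identify $\mathbb F(1)$ with $\mathbb F$. By (5.3),

$$2\sum_ic(g_i)\big(t_1u(h_i)+t_2u(h_{i+1})\big)=0\qquad\text{for all }u\in\mathsf U .$$

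By (iii), this says that the polynomial $\big(\sum_ic(g_i)X^i\big)(t_1+t_2X)$ is zero. Since $\xi\ne0$, we have $(t_1,t_2)\ne0$. Hence $c=0$ by (ii). $\square$

*Proof of Theorem 3.* Choose $m\ge2$ such that $h_\chi$ divides $p^{m-1}$. Take $H'$ from Proposition 5.2 with $n=r^2m^3$, and write

$$\Lambda=\mathcal O[x,y]/\big((1+x)^{p^n}-1,\ (1+y)^{p^n}-1\big).$$

For a pair $I$ of columns, let $d_I$ be the signed minor of $A$ which omits them. The $d_I$ form an alternating matrix which is killed by $A$. The $d_I(0)$ generate the ideal $h_\chi\mathcal O$.

Let $\mathbf w$ be a balanced tensor with the given norm. We may replace it by its alternating part. A balanced element of $\Lambda\otimes\Lambda$ is a unique $\Lambda$-multiple of $\sum_{g\in P}g\otimes g^{-1}$. So, by Lemma 5.1, $\mathbf w$ is described by an alternating matrix $(e_I)$ over $\Lambda\otimes\mathfrak o$ which is killed by $A$, and its norm has coordinates $e_I(0)$. Under every character of $P$, the matrix $A$ has rank $r$, because $\mathrm{Cl}(H')$ is finite. Its kernel is then a plane, so $(e_I)$ and $(d_I)$ are proportional. Hence

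$$e_I\,d_{I'}=e_{I'}\,d_I\qquad\text{for all }I,I'. \tag{5.4}$$

Lift $A$ to $\mathcal O[x,y]$. Modulo $p$, the minors vanish to order at least $r$ at the origin. By Proposition 5.2, their terms of degree $r$ have no common zero in $\mathbb P^1(\mathbb F)$. So there are $\mathcal O$-linear combinations $d,d'$ of the minors whose terms of degree $r$ are coprime modulo $p$. Let $e,e'$ be the same combinations of the $e_I$.

The ring $(\mathcal O/p^m)[[x,y]]$ is free of rank $r^2$ over $(\mathcal O/p^m)[[d,d']]$. Its quotient $\mathcal B$ by $(d^m,d'^m)$ is therefore free over $\mathcal O[d,d']/(p^m,d^m,d'^m)$ and has length $n$. The two relations defining $\Lambda$ lie in the $n$th power of the maximal ideal, so $\mathcal B$ is a quotient of $\Lambda$.

We now work in $\mathcal B\otimes\mathfrak o$. By (5.4), $ed'=e'd$. By freeness, $e\equiv ad\bmod d'^{m-1}$ for some $a$. Then (5.4) gives $d(e_I-ad_I)\equiv0\bmod d'^{m-1}$. By freeness again,

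$$e_I\equiv a\,d_I\bmod(d^{m-1},d'^{m-1}).$$

Set $x=y=0$. Since $p$ divides $d(0)$ and $d'(0)$, we get $e_I(0)\equiv a(0)d_I(0)\bmod p^{m-1}$. So $h_\chi$ divides every $e_I(0)$. Finally, $\mathcal U_\chi$ is a direct summand of $\mathcal O^{r+2}$, so the coordinates of $u_1\otimes u_2-u_2\otimes u_1$ generate the unit ideal. Therefore $h_\chi$ divides $\alpha$. $\square$

## §6. Conclusion and complements.

*Proof of Theorem 1.* For $\chi\ne1$, put

$$C(\chi)=\frac{L''(0,\chi)}{h_\chi\,\mathrm{Reg}(\chi)} .$$

Since $p\nmid|G|$, the units, the class group and the regulator map of $H$ decompose over $\mathfrak o$ into eigenspaces. The field $H$ does not contain $\mu_p$. Dividing the class number formula for $H$ by the one for $E$, we obtain

$$\prod_{\chi\ne1}C(\chi)\in\mathfrak o^\times . \tag{6.1}$$

Up to a unit, $C(\chi)$ does not change when $H$ is replaced by the field cut out by $\chi$, and $p$ remains admissible. If $\chi^2=1$, then (6.1) for that field gives $C(\chi)\in\mathfrak o^\times$. If $\chi^2\ne1$, Theorems 2 and 3 give $C(\chi)\in\mathfrak o$. So all the factors in (6.1) lie in $\mathfrak o$, and each must be a unit. $\square$

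We end by recording where the hypotheses enter. The assumption that $F$ is quadratic makes $H^1$ the middle cohomology of $X$, so that the tensor (4.3) is a cup product. Our argument does not give Theorem 1 for CM fields of higher degree.

The theorem also says nothing at the finitely many primes which are not admissible. We need $p$ unramified in order to have the smooth model $\mathcal X$ and a self-dual lattice at $p$. We need $p\nmid[H:E]$ in order to take eigenspaces. The primes $2$, $3$ and $5$ may divide the index of the level of the theta constants (1.2). The last factor in (0.1) is used only to remove the Euler factors in (4.1).
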